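\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\diam}{{\mathrm{diam}}}
\newcommand{\var}{{\mathrm{var}}}
\newcommand{\cov}{{\mathrm{cov}}}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Zz}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\one}{{\mathbf 1}}

\allowdisplaybreaks

\begin{document}

\title[The Limit Law of Random Geometric Graph Diameter]{The Limit Law of Random Geometric Graph Diameter in the Unit Square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place $n$ independent uniform points in the unit square and join two of them when their Euclidean distance is at most $\lambda$. We determine the limiting distribution of the diameter of this graph for $(\ln n)^{10}/\sqrt n\le\lambda=o(n^{-1/4})$. Up to rounding, the diameter fluctuates on the scale $n^{-2/3}\lambda^{-5/3}$, and its law is given by the minimum of two independent GUE Tracy--Widom variables. The graph distance between two fixed points of any convex region is governed by a single such variable. No exact formulas are known for this model. The proof uses an integration by parts on Poisson space, an analysis of the point where two geodesics merge, and a duality with the directed landscape.
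\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a convex planar region of area $1$. The \emph{random geometric graph} $G=G(\Omega,\lambda,n)$ has $n$ independent uniform points of $\Omega$ for its vertices, and an edge between any two at Euclidean distance at most $\lambda$; see \cite{P03}. Its graph distance $d_G$ counts the hops that a message needs in a wireless network of range $\lambda$, and $\diam(G)$ is the worst case.

Ellis, Martin and Yan \cite{EMY} worked in the unit ball, in any dimension and with any $\ell_p$-metric. They proved that above the connectivity threshold $\diam(G)$ is asymptotic to the geometric diameter divided by $\lambda$. D\'iaz, Mitsche, Perarnau and P\'erez-Gim\'enez \cite{DMPP} reduced the relative error in the plane to $O((n\lambda^2)^{-2/3})$, apart from rounding, when the degree is large enough. Distances in the giant component are treated in \cite{FSS,DGM}. These results locate the diameter but do not describe its distribution, which is our subject.

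Let $F_2$ be the GUE Tracy--Widom distribution function. We assume throughout that
\begin{equation}\label{eq:range}
(\ln n)^{10}/\sqrt n\ \le\ \lambda\ =\ o(n^{-1/4}).
\end{equation}

\begin{theorem}\label{thm:main}
There are numbers $\ell=\lambda\bigl(1-O((n\lambda^2)^{-2/3})\bigr)$ and $s_n=\Theta(n^{-2/3}\lambda^{-5/3})$, depending only on $n$ and $\lambda$, such that the following hold uniformly in the integer $k$.
\begin{enumerate}
\item[(i)] If two fixed interior points $x,y$ of $\Omega$ at distance $\rho>0$ are added as vertices, then
$$\Pr[d_G(x,y)\le k]=1-F_2\Bigl(\frac{\rho/\ell-k}{\rho^{1/3}s_n}\Bigr)+o(1).$$
\item[(ii)] If $\Omega$ is the unit square, then
$$\Pr[\diam(G)\le k]=\Bigl(1-F_2\Bigl(\frac{\sqrt2/\ell-k}{2^{1/6}s_n}\Bigr)\Bigr)^2+o(1).$$
\end{enumerate}
\end{theorem}

Thus, for $\lambda=o(n^{-2/5})$, the variable $(\sqrt2/\ell-\diam(G))/(2^{1/6}s_n)$ converges in law to the minimum of two independent Tracy--Widom variables. If $\lambda n^{2/5}\to\infty$, the diameter is concentrated on two values.

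Theorem~\ref{thm:main} places the hop metric in the Kardar--Parisi--Zhang universality class. Such a limit is expected for planar random metrics in general \cite{DV}, but the classical proofs, beginning with \cite{BDJ}, depend on exact formulas. For rotation-invariant first-passage percolation over distance $k$, the variance bound $k^{1-\epsilon}$ was obtained recently by Basu, Sidoravicius and Sly \cite{BSS1,BSS2} and by Armstrong and Bou-Rabee \cite{ABR}. The note \cite{Note} reports two drafts that propose variance of order $k^{2/3}$ for Riemannian first-passage percolation. The title of one of them refers to two sources, which is also the setting of our \S\ref{sec:merge}. We have not seen these drafts and use no result from them.

The main steps of the proof are
\begin{itemize}
\item a coupling of hop counts with a directed model that has independent layers (Proposition~\ref{prop:coupling} of \S\ref{sec:coupling});
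\item an identity that expresses covariances through a local \emph{mark} at the point where two geodesics merge (Proposition~\ref{prop:ibp} of \S\ref{sec:ibp});
\item tightness of the mark, which gives fluctuations of exact order $k^{1/3}$ (Theorem~\ref{thm:tight} of \S\ref{sec:merge});
\item asymptotic independence of the mark from the large-scale geometry (Theorem~\ref{thm:mix} of \S\ref{sec:mix}); and
\item the identification of the limit (Theorem~\ref{thm:tw} of \S\ref{sec:limit}).
\end{itemize}

Several ideas are borrowed. The exploration in \S\ref{sec:coupling} resembles that of Hammersley lines in \cite{BG}. Section~\ref{sec:scale} is in the spirit of \cite{BSS1,GH}, and uses the tilting argument of \cite{WA} and the counting argument of \cite{CGGK}. Gu and Quastel \cite{GQ} combined Stein's method with Gaussian integration by parts to show that the KPZ equation preserves Brownian motion. Decoupling scales near a special point goes back to Kesten \cite{K86}. Dauvergne and Zhang \cite{DZ} compared a metric with the directed landscape one thin slab at a time.

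\section{Definitions and Notation}

We write $c,C$ for positive constants and $X\lesssim Y$ for $X\le CY$. Constants never depend on $n$, $\lambda$ or the length scales under discussion, and $n$ is always large. Put
$$\delta=(n\lambda^2)^{-2/3},\qquad \gamma=1/100.$$
Let $V(v)=(1-\sqrt{1-\delta v^2})/\delta$ for $|v|\le\delta^{-1/4}$, continued to $\Rr$ with constant second derivative. Then $1\le V''\le1+2\delta^{1/2}$.

At each time in $\Zz+\frac12$ we place a \emph{layer}, an independent Poisson process of unit intensity on $\Rr\times[0,\infty)$. A point $(z,w)$ of a layer has \emph{position} $z$ and \emph{cost} $w$. Let $p=(x,s)$ and $q=(y,t)$, with $s<t$ in $\frac12\Zz$. A \emph{path} from $p$ to $q$ is a Lipschitz function $\pi$ on $[s,t]$, with these endpoints, that visits a point of every layer strictly between $s$ and $t$. Its \emph{weight} is $-\int V(\pi')-\sum w$, where the sum is over the points visited. The largest weight is $L^\circ(p,q)$, and a maximizer is a \emph{geodesic}.

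Geodesics are linear between layers and are almost surely unique for given endpoints. Paths that cross may exchange their tails, so geodesics with ordered endpoints are ordered. At an integer time $u\in(s,t)$,
\begin{equation}\label{eq:comp}
L^\circ(p,q)=\max_z\,\bigl[L^\circ(p;z,u)+L^\circ(z,u;q)\bigr].
\end{equation}
Let $w_i$ be the least cost in the $i$th layer within distance $1$ of the straight line. Following these points, and noting that the first-order terms telescope, we get
\begin{equation}\label{eq:trivial}
-Ck-\textstyle\sum_{i\le k}w_i\ \le\ L^\circ(0,0;y,k)+kV(y/k)\ \le\ 0 .
\end{equation}
Hence $\mu=\E L^\circ(0,0;0,n^2)/n^2$ lies in $[-C,0]$. We set
$$L(p,q)=L^\circ(p,q)-\mu(t-s),\qquad X_k=L(0,0;0,k),\qquad Q(p,q)=\frac{(y-x)^2}{2(t-s)}.$$
From \S\ref{sec:scale} on, weights of paths are centered in the same way.

Let $\|Y\|_*=\sup_{p\ge1}e^{-p}\|Y\|_p$. The vertical and horizontal scales at length $k$ are
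$$\sigma_k=\max_{1\le j\le n^2}(1+\|X_j\|_*)\min\bigl\{(k/j)^{1/10},(k/j)^{2/3}\bigr\},\qquad W_k=\sqrt{k\sigma_k}.$$
By construction,
\begin{equation}\label{eq:reg}
r^{1/10}\le\sigma_{rk}/\sigma_k\le r^{2/3}\qquad(r\ge1).
\end{equation}

\section{From hop counts to passage times\label{sec:coupling}}

Let $\Pi$ be a planar Poisson process of intensity $n$. A \emph{walk of type $1$} has $k$ steps of length at most $\lambda$. A \emph{walk of type $\frac12$} has $k+1$ such steps, the first and last being of length at most $\lambda/2$. Walks start at the origin, and their intermediate points lie in $\Pi$, with repetitions allowed. Let $R_k^\theta$ be the greatest distance that a walk of type $\theta$ can reach along a given ray. Its law does not depend on the ray.

\begin{proposition}\label{prop:coupling}
Let $k\le n^2$, $\theta\in\{\frac12,1\}$ and $s=\theta-\frac12$. The layers can be coupled with $\Pi$ so that the following holds outside an event of probability $e^{-c\ln^3n}$. No walk of type $\theta$ ends to the right of the curve
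$$y\mapsto\bigl(k\lambda+\lambda\delta L^\circ(0,s;y,s+k),\ \lambda\delta^{1/2}y\bigr).$$
For $|y|\le k\delta^{-1/4}/2$, the geodesic to $(y,s+k)$ has costs $O(\ln^3n)$ and velocities $y/k+O(\ln^{5/2}n)$, and it corresponds to a walk ending at the point of the curve with parameter $y$.
\end{proposition}

\begin{proof}
Put $\Lambda=\ln^3n$. Call a layer \emph{dense} if every unit interval in $[-2n^4,2n^4]$ contains a point of cost at most $\Lambda$. If $\varphi''\ge-5$ and $|z|\le n^4$, then a dense layer has a point $(z',w)$ with
\begin{equation}\label{eq:dense}
\varphi(z')-w\ge\varphi(z)-2\Lambda ,
\end{equation}
as one sees by choosing the better side of $z$.

Let $f_i(z)$ be the value of $L^\circ$ from $(0,s)$ to position $z$ at the time of the $i$th layer. It depends only on earlier layers. Represent $(z,w)$ in the $i$th layer by the planar point
$$\bigl((\theta+i-1)\lambda+\lambda\delta(f_i(z)-w),\ \lambda\delta^{1/2}z\bigr).$$
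As long as the earlier layers are dense, we take the points with $|z|\le n^4$ and $0\le w\le1/(2\delta)$ from $\Pi$. All other points are sampled afresh. By \eqref{eq:dense} we have $f_{i+1}\ge f_i-2\Lambda$, so each band of $\Pi$ that we use lies to the right of the previous ones. The layers therefore have the correct law. Assume from now on that they are all dense.

Suppose that the $i$th point of a walk is represented by $(z,w)$ with $w\ge0$, and the next by $(z',w')$. The step has length at most $\lambda$, so
$$f_{i+1}(z')-w'\le f_i(z)-w-V(z'-z).$$
The right side is at most $f_{i+1}(z')$, either because $(z,w)$ belongs to the layer or by \eqref{eq:dense}. Thus $w'\ge0$. The end steps are treated alike, with $\theta V(\cdot/\theta)$ in place of $V$. This proves the first assertion.

By \eqref{eq:trivial} the geodesic stays in $|z|\le n^4$, and by \eqref{eq:dense} its costs are at most $2\Lambda$. On a stretch of length $m$ with mean velocity $\bar v$, \eqref{eq:trivial} and $V''\ge1$ give $\int(\pi'-\bar v)^2\lesssim m\Lambda$. Repeated halving now gives the bound on the velocities. They are below $\delta^{-1/4}$, where $V$ describes the circle exactly, so the planar steps have admissible lengths.
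\end{proof}

Rotation invariance now supplies curvature.

\begin{corollary}\label{cor:curv}
For $k\le n^2$ and all $y$, with $Q=y^2/(2k)$,
$$\bigl\|\bigl(|L(0,0;y,k)+Q|-C\delta^{1/4}Q\bigr)_+\bigr\|_*\lesssim\sigma_k.$$
For $|y|\le k\delta^{-1/8}$, the distribution function of $L(0,0;y,k)+Q$ lies between those of $X_k\pm C\delta^{1/2}Q$, up to an error $Ce^{-c\ln^3n}$.
\end{corollary}

\begin{proof}
Let $|y|\le k\delta^{-1/8}$. The curve of Proposition~\ref{prop:coupling} is nearly vertical and meets each relevant ray once. Up to the stated error, we therefore have $\Pr[L^\circ(0,0;y,k)\ge t]=\Pr[L^\circ(0,0;0,k)\ge t']$ whenever
$$(k/\delta+t')^2=(k/\delta+t)^2+y^2/\delta .$$
Only $|t|\le k\delta^{-1/2}$ matters, and there $t'-t=Q(1+O(\delta^{1/2}))$. By \eqref{eq:trivial}, the exceptional event contributes at most $Cn^2p\,e^{-c(\ln^3n)/p}\lesssim e^p$ to the $L^p$ norm. For $|y|>k\delta^{-1/8}$ we have $k\lesssim\delta^{1/4}Q$, and \eqref{eq:trivial} suffices.
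\end{proof}

\section{The scale of the fluctuations\label{sec:scale}}

Here we show that $\sigma_k$ is both an upper and a lower bound for the fluctuations. Its order of magnitude is found in \S\ref{sec:merge}.

Let $\eta$ be a large constant multiple of $\delta^{1/4}$, so that $\eta\to0$. For a time interval $I$ of length at most $4k$, let $Z(I,z,k)$ be the least $Z\ge1$ such that
\begin{equation}\label{eq:env}
|L(p,q)+Q(p,q)|\le\eta Q(p,q)+Z\sigma_k\Bigl(\frac{t-s}k\Bigr)^{1/20}\Bigl(1+\frac{|x-z|+|y-z|}{W_k}\Bigr)^\gamma
\end{equation}
for all $p=(x,s)$ and $q=(y,t)$ with times in $I$. When the times under discussion form an interval $[0,N]$, we put
$$K^*(z,t,k)=\max_{k'=k,2k,4k,\ldots\le2N}(k'/k)^{-2\gamma}\,Z\bigl([t-k',t+k']\cap[0,N],z,k'\bigr).$$
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:env}
\textup{(a)} Let $k\le n^2/100$ and $A\ge1$. Let $E_A$ be the supremum of $(|L+Q|-\eta Q)_+((t-s)/k)^{-1/20}$ over times in $[0,4k]$ and positions in $[-AW_k,AW_k]$. Then $\|E_A\|_p\le CA^{C/p}e^p\sigma_k$ for all $p\ge C$. Consequently every moment of $Z$ and of $K^*$ is bounded.

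\textup{(b)} Suppose that $I$ is cut at integer times into intervals $I_m$, with dyadic scales $k_m\le k$, each scale occurring boundedly often. If $Z(I_m,z,k_m)\le K(k/k_m)^\gamma$ for all $m$, then $Z(I,z,k)\lesssim K^2$.

\textup{(c)} Let $K\ge K^*(z,t,k)$. Let $\pi$ be defined on $[u,u']\subseteq[0,N]$, where $u'-u\ge k$, and let it pass through a point within $AW_k$ of $z$ and within time $8k$ of $t$. Suppose that $\pi$ is a path, or two paths joined at that point, with weight within $K\sigma_k$ of the optimum. Suppose also that $|\pi(u')-\pi(u)|\le A((u'-u)/k)^{2\gamma}W_{u'-u}$. Then
$$|\pi(s)-z|\lesssim(K+A)(k'/k)^{2\gamma}W_{k'}\qquad\text{for }k'\ge k,\ |s-t|\le k'.$$
\end{lemma}

We record some consequences. Cut a geodesic into three pieces and apply \eqref{eq:env}. This gives
\begin{equation}\label{eq:holder}
|\pi(s)-\pi(s')|\le CW_k(|s-s'|/k)^{1/2},
\end{equation}
where $C$ depends polynomially on $Z$ and on the rescaled endpoints. Rerouting the ends of a geodesic then shows that the fields $L(xW_k,sk;yW_k,tk)/\sigma_k$ are asymptotically equicontinuous as $n,k\to\infty$. Each subsequential limit $\cM$ is continuous and satisfies \eqref{eq:comp}. By Corollary~\ref{cor:curv}, the law of $\cM(0,0;y,t)+y^2/(2t)$ does not depend on $y$. Finally, resampling $\epsilon k$ consecutive layers changes a rescaled passage time by $O(\epsilon^c)+o(1)$ in every $L^p$.

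\begin{proposition}\label{prop:nondeg}
For every $k\le n$ there are $k',k''\in[ck,Ck]$ with $\var[X_{k'}]\ge c\sigma_k^2$ and $\Pr[X_{k''}\ge c\sigma_k]\ge c$. Also $\sigma_1\le C$.
\end{proposition}

\begin{proof}
Call $j$ a \emph{record} if $\sigma_j=1+\|X_j\|_*$. If the maximum defining $\sigma_k$ is attained at $j$, then by \eqref{eq:reg} $j$ is a record, and $\sigma$ is an exact power between $j$ and $k$. We prove the two bounds at records, and show that $j/k$ is bounded above and below.

\textbf{Step 1.} \emph{The variance bound holds at every record $j$.} Otherwise there is a sequence of records along which $\var[X_{j'}]=o(\sigma_j^2)$ for all $j'\le n^2$ of the order of $j$. Since $X_1$ is nondegenerate, $j\to\infty$. A limit $\cM$ at scale $j$ is then deterministic, so by \eqref{eq:comp} the function $\cM(0,0;0,t)$ is linear in $t$. It is $O(t^{2/3})$ for large $t$, and it vanishes at $t=\lim n^2/j$ if this limit is finite. Hence it is zero, and $\|X_j\|_p=o(\sigma_j)$ for every fixed $p$.

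To treat large $p$, cut $[0,j]$ into $r$ blocks of length about $k=j/r$. A path that goes a distance $AW_k/2$ from the axis has $\sum Q\ge cA^2\sigma_k/r$. Thus $|X_j|\le\sum_iY_i$, where the variables
$$Y_i=\sup_{A=1,2,4,\dots}\bigl(E_A^{(i)}-c(A^2-1)\sigma_k/r^2\bigr)$$
refer to the separate blocks and are independent. Applying Lemma~\ref{lem:env}(a) with exponent $p+C$ and summing over $A$ gives $\|Y_i\|_p\lesssim r^{C/p}e^p\sigma_k$. The second largest $Y_i$ has $L^p$ norm at most $r^{2/p}\max_i\|Y_i\|_{p/2}$. Therefore
$$\|X_j\|_p\lesssim r^{C/p}\,(1+re^{-p/2})\,r^{-1/10}e^p\sigma_j .$$
For a large fixed $r$ and all large $p$, this is at most $e^p\sigma_j/2$. So $j$ is not a record, a contradiction.

\textbf{Step 2.} \emph{The maximum defining $\sigma_k$ is attained at some $j\le Ck$.} Otherwise, for a large fixed $r$ and $k_1=\lceil j/r\rceil$, we have $\sigma_j\ge cr^{2/3}\sigma_{k_1}$. Take $j'$ from Step 1 and cut $[0,j']$ into blocks of length $k_1$. By \eqref{eq:env}, the displacement of the geodesic is $O(r^2W_{k_1})$ in every $L^p$. Resampling a block therefore lowers $X_{j'}$ by $O(r^{2\gamma}\sigma_{k_1})$ in $L^2$, since the term $\eta Q$ is negligible for fixed $r$. The Efron--Stein inequality gives $\var[X_{j'}]\lesssim r^{1.04}\sigma_{k_1}^2$, contrary to Step 1. In particular $\sigma_1\le C$.

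\textbf{Step 3.} \emph{The probability bound holds at every record $j\le Cn$.} Otherwise some limit satisfies $\cM\le-Q$ everywhere. (If $j$ stays bounded, the limit has discrete times.) By Step 1 we have $\E\cM(0,0;0,t)<0$ for some $t$. Choose $\epsilon$ so that the maximum of $\cM(x,0;y,t)$ over $|x|,|y|\le\epsilon$ has negative mean.

As $m\to\infty$, the value $\cM(0,0;0,mt)$ is $o(m)$ in probability. The positions of its geodesic at multiples of $t$ thus have $\sum Q=o(m)$, and total variation $o(m)$. Track these positions by a point of $\epsilon\Zz$ that moves only when it is more than $\epsilon$ away. It moves $o(m)$ times, and it has $e^{o(m)}$ possible histories. For each history, the weight is at most a sum of $m-o(m)$ independent copies of the maximum above. Such a sum exceeds $-o(m)$ with probability at most $e^{-cm}$, a contradiction.

By \eqref{eq:holder} we may also require the path of weight $c\sigma_j$ to stay within $CW_j$ of the axis. Call such a path a \emph{boost}.

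\textbf{Step 4.} \emph{The maximum is attained at some $j\ge ck$.} Otherwise $\sigma$ grows with exponent $1/10$ from $j$ to $rk_1$, where $k_1=mj$ and $m,r$ are large constants. Cut $[0,rk_1]$ into $r$ blocks. Let $u_iW_{k_1}$, with $u_i\in\Zz$, be the grid point nearest to the geodesic at the start of block $i$, and let $Z_i$ be the value of $Z$ for this block and center. Put $\Delta=1+\frac1r\sum|u_{i+1}-u_i|$.

Among all sequences $(u_i)$ with a given dyadic bound $\Delta$, there are at most $(C\Delta r^2/\nu^2)^\nu$ ways to choose $\nu$ blocks and their centers. The probability that $Z_i^2>2^l$ at all of them is at most $(C2^{-8l})^\nu$. Take $\nu=\lceil C'r\Delta^{0.6}2^{-3l}\rceil$ and sum over $l$ and $\Delta$. With probability $0.9$ we get $\sum Z_i^2\lesssim r\Delta^{0.6}$. On the other hand, \eqref{eq:env} gives
$$\textstyle\sum(u_{i+1}-u_i)^2\lesssim\sum Z_i^2+|X_{rk_1}|/\sigma_{k_1}.$$
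So, with probability $\frac12$, $\Delta$ is bounded, and $Z_i$ and $|u_{i+1}-u_i|$ are bounded on half of the blocks. These bounds do not depend on $m$. We may also assume $|u_i|\le r^{0.6}$, because $W_{rk_1}=r^{0.55}W_{k_1}$.

For each block and each $|u|\le r^{0.6}$, consider the event that a string of boosts runs along the middle third of the block at position $uW_{k_1}$. These events are increasing and independent, and each has probability at least $c(m)$. A string has weight at least $cm^{0.9}\sigma_{k_1}$. For large $m$, rerouting through it gains $\sigma_{k_1}$ in each block where the bounds above hold.

Impose each event independently with probability $r^{-0.8}$. By the inequality of Harris and the theorem of Strassen, this can be done by adding points. The mean of $X_{rk_1}$ rises by at least $cr^{0.2}\sigma_{k_1}$. But there are $O(r^{1.6})$ events, so the new law has a density bounded in $L^2$, uniformly in $r$. The mean can therefore rise only by $C\sigma_{rk_1}=Cr^{0.1}\sigma_{k_1}$. This is a contradiction for large $r$.
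\end{proof}

By \eqref{eq:reg}, stringing together boosts of a much smaller scale gives the following.

\begin{corollary}\label{cor:spike}
Fix $\epsilon,A>0$. For all large $k\le n$, with probability bounded below, a given box of duration $\epsilon k$ and width $\epsilon W_k$ contains a path of weight at least $A\sigma_k$.
\end{corollary}

We call such a path a \emph{spike}. Conditioning on a spike tilts each layer, given the earlier ones, by an increasing function. A spike can therefore be \emph{inserted} by adding points to the box, one layer at a time. The resulting law has bounded density, and this remains true if the additions stop at any fixed time.

\section{Integration by parts\label{sec:ibp}}

We allow passage times with boundary data,
$$S=\max_{x,y}\,[f(x)+L(x,s;y,t)+g(y)],$$
where $f$ and $g$ are continuous on compact intervals, possibly single points. Suppose that the geodesic $\pi$ enters the layer at time $i$ with velocity $v^-$ and leaves it with velocity $v^+$. We put $\alpha_i(\pi)=V'(v^+)-V'(v^-)$ and write $w_i$ for the cost paid there.

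\begin{proposition}\label{prop:ibp}
Let $S,S_1,\dots,S_m$ have geodesics $\pi,\pi_1,\dots,\pi_m$. Let $F=F(S_1,\dots,S_m)$ be smooth with bounded gradient. Then
$$\E[F\alpha_i(\pi)]=\sum_j\E\Bigl[\partial_jF\cdot w_i\bigl(\alpha_i(\pi)-\alpha_i(\pi_j)\bigr)\one\{\pi,\pi_j\text{ share their point at time }i\}\Bigr].$$
\end{proposition}

\begin{proof}
Condition on the other layers. Then $S=\max(\varphi(z)-w)$ over the points of layer $i$, where $\varphi$ is locally Lipschitz and decays quadratically. At the maximizer, $\alpha_i(\pi)=\varphi'(z)$. Define $\varphi_j$ likewise. The Mecke formula and the substitution $u=\varphi(z)-w$ give
$$\E[F\alpha_i(\pi)]=\E\int_S^\infty\!du\int dz\ F\Bigl(\bigl(S_j\vee(u+\varphi_j(z)-\varphi(z))\bigr)_j\Bigr)\,\frac{d}{dz}(\varphi(z)-u)_+ .$$
Integrate by parts in $z$. The integrand becomes
$$(\varphi(z)-u)_+\sum_j\partial_jF\cdot(\varphi'-\varphi_j')(z)\,\one\{u+\varphi_j(z)-\varphi(z)>S_j\}.$$
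The Mecke formula, read backwards, completes the proof.
\end{proof}

Let $\pi_1\le\pi_2$ be the geodesics of $S_1,S_2$, with the same terminal data. Once they share a point they coincide. Let $\tau$ be the time of their first common point, the \emph{merge point}. Their \emph{mark} is
$$J=w_\tau\bigl(\alpha_\tau(\pi_2)-\alpha_\tau(\pi_1)\bigr)\ge0 .$$
If they share no point, then $J=0$ and $\tau$ is the final time.

\begin{corollary}\label{cor:ward}
Let $\beta\ge0$ be $(C/k)$-Lipschitz, supported on a time interval of length $Ck$, and zero at both end times. If $Y$ and $Y'$ depend only on layers outside this interval, then
$$\E[\beta(\tau)J]\lesssim\|S_2-S_1-Y\|_2\,\bigl(\|S_2-Y'\|_2+\sigma_k\bigr)/W_k .$$
\end{corollary}

\begin{proof}
Put $P=\sum_i\beta(i)\alpha_i(\pi_2)=-\int\beta'V'(\pi_2')$. Proposition~\ref{prop:ibp} gives $\E[\beta(\tau)J]=-\E[(S_2-S_1-Y)P]$. Translate each layer $i$ by $\pm W_k\beta(i)$, which preserves the law, and let $S^\pm$ be the new value of $S_2$. The translated geodesic shows that $\pm W_kP\le S^\pm-S_2+C\sigma_k$. Now use Cauchy--Schwarz.
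\end{proof}

\section{The merging of two geodesics\label{sec:merge}}

From now on all lengths are $O(n^{3/4})$. A \emph{triple} of length $N$ consists of two sources $a_1<a_2$ at time $0$ and a sink $b$ at time $N$, all of size $O(W_N)$. The sink is random, independent of the layers, with density $O(1/W_N)$. Put
$$h_j(p)=L(a_j,0;p),\quad g(p)=L(p;b,N),\quad S_j=h_j(b,N),\quad \xi_j=S_j-h_j-g .$$
Thus $\xi_j(p)$ measures the loss from passing through $p$. Let $D=h_2-h_1$. Exchanging tails shows that $D$ is nondecreasing in space. It also shows that $D$ does not decrease along geodesics from $a_1$, and does not increase along geodesics from $a_2$.

A point $(z,t)$ is \emph{$K$-active at scale $k$} if
$$16k\le t\le N-16k,\qquad K^*(z,t,k)\le K,\qquad \xi_1(z,t),\,\xi_2(z,t)\le K\sigma_k .$$
Apply Lemma~\ref{lem:env}(c) to the best routes through such a point, and then to geodesics between the triple and the box $|x-z|\le AW_k$, $|s-t|\le8k$. These geodesics obey \eqref{eq:holder} during $[t-12k,t+12k]$, with $C=C(K,A)$. By rerouting them, we see that $h_1$, $h_2$ and $g$ vary by at most $C\sigma_k$ on the box.

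A \emph{site} of scale $k$ is a point $(z,t)\in W_k\Zz\times k\Zz$. Its \emph{mass} is $D(z+W_k,t)-D(z-W_k,t)$.

\begin{lemma}\label{lem:excl}
For $k\ge k_0(K)$ and every $m>0$, the expected number of $K$-active sites with mass in $[m,2m]$ is at most $C(K)$.
\end{lemma}

\begin{proof}
Let $(z,t)$ be such a site. On one of the three thirds of $[z-W_k,z+W_k]$, the function $D$ increases by less than $m$. Let $x_0$ be the center of that third, and put
$$B=[x_0-\epsilon W_k,x_0+\epsilon W_k]\times[t+\epsilon k,t+2\epsilon k].$$
For small $\epsilon=\epsilon(K)$, the geodesics from the sources to $B$ pass through that third at time $t$. Hence $D$ oscillates by less than $m$ on $B$.

Insert a spike in $B$. Let $H$ be the largest weight of a segment that begins and ends at Poisson points of $B$. A path from $a_j$ to the sink that uses a new point has weight at most $h_j(z,t)+g(z,t)+H+C\sigma_k$, where $h_j$ and $g$ have their old values. Up to $C\sigma_k$, this is achieved by a path through either of the points $(z\pm W_k,t)$. So the new $\xi_j$ are at most $C_1\sigma_k$ at these two points, where $C_1$ does not depend on $H$. Choose the spike so strong that every path within $C_1\sigma_k$ of optimal uses a new point.

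In the new configuration, for integer $s$, put
$$\Gamma(s)=\max\{D(x,s):\xi_2(x,s)\le C_1\sigma_k\}-\min\{D(x,s):\xi_1(x,s)\le C_1\sigma_k\}.$$
This function is nonincreasing, by the monotonicity of $D$ along geodesics, and $\Gamma(t)\ge m$. Suppose that $\xi_2(x,t+k)\le C_1\sigma_k$, and let $p$ be the first new point on the geodesic from $a_2$ to $(x,t+k)$. The insertion leaves $h_2(p)$ unchanged and does not lower $h_1(p)$. So $D(x,t+k)$ is at most the old value of $D(p)$. Together with the same argument for $a_1$, this gives $\Gamma(t+k)<m$.

A configuration has at most one $t\in k\Zz$ with $\Gamma(t)\ge m>\Gamma(t+k)$. Moreover, the new geodesic from $a_1$ is within $CW_k$ of $z$ at time $t$. Thus the new configuration determines the site up to $C$ choices. Since insertion has bounded density, the lemma follows.
\end{proof}

The merge point might lie in an irregular region, so we must look at many scales. Fix a dyadic base scale $k_0=2^{l_0}\ge2$ and a site $(z,t)$ of that scale. Its \emph{cell} is $[z,z+W_{k_0}]\times[t,t+k_0]$. The cell is \emph{near} if it contains a point with $\xi_1,\xi_2\le\sigma_{k_0}$. For $l_0\le l\le l_1=\lceil\log_2N\rceil+1$, put
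$$t_l=2^l\lfloor t/2^l\rfloor,\qquad I_l=[t_l-2^l,\,t_l+2^{l+1}]\cap[0,N].$$
Let $\cF_l$ be generated by $b$ and the layers outside $I_l$. A level $i$ is \emph{admissible} if $32\cdot2^i\le\min(t,N-t)$. For such $i$, deleting the layers of $I_i$ and closing the gap gives the \emph{shortened model}. Let $x_{j,i}$ be the position at the cut of its geodesic from $a_j$. This position is $\cF_i$-measurable.

Let $Z_l(x)$ be the largest value of $Z(I,x,2^l)$ over the components $I$ of $I_l\setminus I_{l-1}$, where $I_{l_0-1}=\emptyset$. Put
$$Y_l=\max\Bigl\{Z_l(z),\ \max_{j,\ i\ge l\text{ admissible}}2^{-\gamma(i-l)}Z_l(x_{j,i})\Bigr\}.$$
The conditional moments of $Y_l$ given $\cF_l$ are bounded. Level $l'$ \emph{spoils} level $l$ if $Y_{l'}>K2^{\gamma|l-l'|}$. A level that is not spoiled is \emph{good}.

\begin{lemma}\label{lem:levels}
\textup{(a)} Given $q$, the following holds for large $K$. Conditionally on $\cF_i$, the probability that $m$ levels in $[l_0,i]$ are spoiled by levels $l'\le i$ is at most $2^{i-l_0+1-qm}$. The same bound holds unconditionally, with no restriction on $l'$.

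\textup{(b)} There are $C_1$ and $K'$, depending on $K$, with this property. Suppose that the cell is near and that $i$ is good and admissible, and put $k=2^i$. Then the geodesics between the triple and the cell are within $C_1W_k$ of $z$ during $I_i$. Moreover, every site $(z',t_i-k)$ of scale $k$ with $|z'-z|\le4C_1W_k$ is $K'$-active, both in the original and in the shortened model.
\end{lemma}

\begin{proof}
(a) Level $l'$ spoils at most $\nu=(1+2\gamma^{-1}\log_2(Y_{l'}/K))\one\{Y_{l'}>K\}$ levels. For large $K$ we have $\E[2^{q\nu}\mid\cF_{l'}]\le2$, and Markov's inequality applies. For the second statement, replace $Y_i$ by $\max_{l'\ge i}2^{-\gamma(l'-i)}Y_{l'}$.

(b) Lemma~\ref{lem:env}(b) gives $K^*\lesssim K^2$ in both models. The near point is therefore active, and the assertions about the original model follow. They give
$$S_j\le h_j(z',t_i-k)+g(z',t_i+2k)+C\sigma_k .$$
On the other hand, crossing $I_i$ at position $x_{j,i}$, one component at a time, costs at most $CK\sum_{l\le i}2^{2\gamma(i-l)}\sigma_{2^l}\le C\sigma_k$. So the optimum in the shortened model is at most $S_j+C\sigma_k$, as required.
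\end{proof}

We need one estimate near the sink. Let $m_k(A)$ be the oscillation of $D$ over the points within $AW_k$ of $b$ and within time $Ck$ of $N$. Then
\begin{equation}\label{eq:sink}
\|m_k(A)\|_4\lesssim A^C(k/N)^c\sigma_k .
\end{equation}
To see this, let $K=K^*(b,N,k)$. By Lemma~\ref{lem:env}(c), $m_k(A)\lesssim(K+A)^C\sigma_k$. It is also at most the increment of $D$ over $b\pm C(K+A)W_k$ at a fixed earlier time. Since $b$ has bounded density, the increment over $b\pm\Lambda W_k$ has mean $O(\Lambda W_k\sigma_N/W_N)=O(\Lambda(k/N)^{1/6}\sigma_k)$, provided $\Lambda W_k\le W_N$. Take $\Lambda=A(N/k)^{1/12}$ and interpolate.

At a layer time put $\varphi_j=h_j+g$ and $d(z)=\max_j(\max\varphi_j-\varphi_j(z))$. Neither depends on that layer. Define
$$\cN(t_0)=\sum_{\text{layers after time }t_0}\ \int e^{-d(z)}D'(z)\,dz .$$

\begin{proposition}\label{prop:N}
We have $\E\,\cN(t_0)\lesssim1+\ln^+\min\{N/t_0,\ W_N/(a_2-a_1)\}$.
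\end{proposition}

\begin{proof}
Give each near cell of scale $k_0$ the weight $\nu=\min(1,\operatorname{osc}D/\sigma_{k_0})$, where the oscillation is over the cell. In a layer we have $\xi_j\le d$, and $D$ varies by at most $2x$ on $\{d\le x\}$. So the part of $\cN$ with $d\le\sigma_{k_0}$ is at most $2k_0\sigma_{k_0}\sum\nu$. It gains a factor $e^{-\sigma_{k_0/2}}$ if also $d>\sigma_{k_0/2}$. The part with $d>\sigma_N$ is $O(N\sigma_Ne^{-\sigma_N})$. It thus suffices to prove the stated bound for $\E\sum\nu$, uniformly in dyadic $k_0$ above a large constant. Fix a large $q$, and take $K$ from Lemma~\ref{lem:levels}.

Consider the cells whose lowest good level $i$ is admissible, and put $k=2^i$. By Lemma~\ref{lem:levels}(b), $\operatorname{osc}D$ is at most the total mass of boundedly many nearby sites of scale $k$ that are active in the shortened model. This bound is $\cF_i$-measurable. Lemma~\ref{lem:excl}, applied to a triple of length $N-3k$ and summed over dyadic $m\lesssim\sigma_k$, shows that the expected total mass of all such sites is $O(\sigma_k)$. Each site serves at most $C(k/k_0)^2$ cells. Since $i$ is good, the lower levels are all spoiled by levels $l'\le i$, which has conditional probability at most $2(k/k_0)^{1-q}$. These cells therefore contribute $O((k/k_0)^{4-q})$, and this is summable over $i$.

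Group the remaining cells by their largest admissible scale $k$, taking $k=k_0$ if there is none. The probability of having no good admissible level is $O((k/k_0)^{1-q})$. If $t\le N/2$, Lemma~\ref{lem:env}(c) shows that a near cell has $|z-a_1|,|z-a_2|\lesssim K^*(z,t,k)W_k$. By H\"older's inequality, the group contributes $O\bigl((1+(a_2-a_1)/W_k)^{-1}\bigr)$. Summing over $t_0\lesssim k\lesssim N$ gives the stated bound. If $t>N/2$, a near cell has $|z-b|\lesssim K^*(z,t,k)W_k$. By \eqref{eq:sink} the group then contributes $O((k/N)^c)$, which is summable.
\end{proof}

Call a sequence of triples \emph{separated} if $N\to\infty$ and $a_2-a_1\ge cW_N$.

\begin{theorem}\label{thm:tight}
\textup{(i)} For every $p\ge1$, $\E J^p\lesssim1+\ln^+(W_N/(a_2-a_1))$.

\textup{(ii)} We have $\sigma_k=\Theta(k^{1/3})$.

\textup{(iii)} For separated triples, $J$ is tight in $(0,\infty)$ and $\tau/N$ is tight in $(0,1)$.

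\textup{(iv)} If $N\to\infty$ and $(a_2-a_1)/W_N\to0$, then $\tau/N\to0$ in probability.
\end{theorem}

\begin{proof}
(i) Condition on all layers but one, and note that $\varphi_j''\ge-5$. It follows that $\sqrt{\max\varphi_j-\varphi_j}$ is Lipschitz, and hence $D'\lesssim\sqrt d$. It also follows that a point $(z,w)$ is optimal for $a_j$ with probability at most
$$\exp\bigl(-c(\max\varphi_j-\varphi_j(z)+w)^{3/2}\bigr).$$
A common point of the two geodesics is the merge point exactly when $D'(z)>0$, and then $J=wD'(z)$. The Mecke formula gives $\E J^p\lesssim\E\,\cN(0)$.

The same computation bounds the lower tail of $J$ on $\{\tau\ge t_0+2\}$. A merge with $D'\ge\epsilon$ and $w\le\epsilon^2$ has probability $O(\epsilon\,\E\,\cN(t_0))$. A merge with $D'<\epsilon$ requires the geodesics to use points $z_1<z_2<z_1+\epsilon$ in the previous layer. Given the first cost, the second must then lie in an interval of length $D(z_2)-D(z_1)$. So this has probability $O(\epsilon^2\E\,\cN(t_0))$. If the geodesics never merge, then either such a pair occurs in the last layer or $D'(b,N)\ge\epsilon$. Also $\E D'(b,N)\lesssim\sigma_N/W_N\to0$. Thus, as $N\to\infty$,
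\begin{equation}\label{eq:lower}
\Pr[J<\epsilon^3,\ \tau\ge t_0+2]\lesssim\epsilon\,\E\,\cN(t_0)+o(1).
\end{equation}

We next prove the upper bound in (ii). By Proposition~\ref{prop:nondeg} it suffices to treat large $N$ with $\var[X_N]\ge c\sigma_N^2$. Let $b$ be uniform on $[-W_N,W_N]$, and put $T_x=L(x,0;b+x,N)$. Then $\partial_xT_x=-\sum_i\alpha_i$. By Proposition~\ref{prop:ibp}, $-\E[T_0\,\partial_xT_x]$ is the mean of two terms, one from the first common point of the geodesics and one from the last. When there is a common point, exchanging tails shows that the first term is the mark of the triple $(0,x;b)$. The second is the mark of a triple in reversed time. By (i),
$$\E\,\cov(T_0,T_{\epsilon W_N}\mid b)-\E\,\cov(T_0,T_{W_N/\epsilon}\mid b)\le C(\epsilon)W_N .$$
For small $\epsilon$ the first term is at least $c\sigma_N^2$, by equicontinuity. The second is a small multiple of $\sigma_N^2$, because the two geodesics are likely to stay in disjoint strips. Hence $\sigma_N^2\lesssim W_N$, that is, $\sigma_N\lesssim N^{1/3}$.

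Now apply Corollary~\ref{cor:ward} to the times at distance about $k$ from $N$. For $Y$ and $Y'$ take the values of $D$ and $h_2$ at $(b,N-8k)$. By \eqref{eq:sink} and Lemma~\ref{lem:env}(c), these times contribute $O((k/N)^c)$ to $\E J$. Summing over dyadic $k\le\epsilon N$ and using \eqref{eq:lower}, we find that $\Pr[\tau>(1-\epsilon)N]$ is small when $\epsilon$ is small and $N$ is large. Corollary~\ref{cor:ward} with $k=N$ gives
\begin{equation}\label{eq:middle}
\E\bigl[J;\ \epsilon N\le\tau\le(1-\epsilon)N\bigr]\le C(\epsilon)\,\|S_2-S_1\|_2\,\sigma_N/W_N .
\end{equation}
In the setting of (iv) the right side tends to zero, and \eqref{eq:lower} proves (iv). For separated triples, \eqref{eq:holder} excludes early merging, and \eqref{eq:lower} proves (iii). Finally, (iii) and \eqref{eq:middle} give $\sigma_N^2\gtrsim W_N$, which completes (ii).
\end{proof}

\section{Asymptotic independence of the mark\label{sec:mix}}

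\begin{theorem}\label{thm:mix}
Consider separated triples. Let $\Phi$ be a bounded Lipschitz function of $\tau/N$ and of finitely many passage times of length $N$, divided by $\sigma_N$, whose endpoints are $O(W_N)$ and may depend on $b$. Then $\E[\Phi J]-\E\Phi\cdot\E J\to0$. For two separated sequences with lengths of the same order, the values of $\E J$ differ by $o(1)$.
\end{theorem}

The idea is to alter the configuration near the merge point, so that the geodesics merge inside a freshly sampled box in a standard way.

\begin{proof}
By Theorem~\ref{thm:tight}(i) we may truncate $J$ and treat it as bounded. Fix $\epsilon>0$. We use the levels $i\in[l_1-M,l_1]$, where $M$ is the last constant to be chosen and $N\to\infty$ afterwards. We write $k=2^i$, and $\approx$ for equality up to $O(\epsilon)$.

\textbf{Step 1.} Partition space-time into nested boxes, those of level $l$ having duration $2^l$ and width $2^{\lceil2l/3\rceil}$. Shift the partitions by an independent uniform vector. Let $\cG_l$ be generated by the shift, the sink, the box of level $l$ that contains the merge point, and the Poisson points outside that box. These $\sigma$-fields increase as $l$ decreases, so $J_l=\E[J\mid\cG_l]$ is a martingale. Hence for each fixed $C_2$,
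\begin{equation}\label{eq:mart}
\frac1M\sum_i\|J_{i-C_2}-J_{i+C_2}\|_2^2=O(C_2/M).
\end{equation}
By the resampling bound of \S\ref{sec:scale} and a union bound over boxes, $\Phi$ is close in $L^1$ to a $\cG_l$-measurable variable when $2^l/N$ is small. It therefore suffices to find numbers $\chi_k$, which do not depend on the triple, and a constant $C_2$, such that $\E|J_{i+C_2}-\chi_k|\approx0$ on average over $i$.

\textbf{Step 2.} Use Lemma~\ref{lem:levels} with $l_0=l_1-M$. By (a) and a union bound over $C^M$ cells, we can fix $K$ so that the cell of the merge point has at most $\epsilon M$ spoiled levels, with probability $\approx1$. By Theorem~\ref{thm:tight}(iii), most levels are admissible. At a good admissible level, (b) provides active sites near the merge point.

We claim that one of them is likely to have mass at least $m_0\sigma_k$, for a small constant $m_0$. Let $(z',t_i-k)$ be active in the shortened model, and condition on the layers outside $I_i$. Restrict $h_1,h_2$ at the start of $I_i$, and $g$ at its end, to the interval $z'\pm2C_1W_k$. Let $m$ be the increment of $D$ on this interval. By Corollary~\ref{cor:ward}, the mean mark of the restricted problem in the middle third of $I_i$ is $O(m\sigma_k/W_k)=O(m/\sigma_k)$. When $z'$ is the site nearest to the cell of the merge point, the restricted mark equals $J$. Sum over the sites whose neighbors in this interval are all active with mass below $m_0\sigma_k$. By Lemma~\ref{lem:excl} the total is $O(m_0)$. Since $1/J$ is tight, the claim follows.

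Call a site \emph{ripe} if it is $K'$-active in both models and has mass at least $m_0\sigma_k$. Let $\mathcal S_i$ be the event that there is a ripe site within $CW_k$ and time $3k$ of the merge point. We have shown that $\Pr[\mathcal S_i]\approx1$ on average over $i$.

We shall also use the following remark. The expected number of sites that have mass at least $m_0\sigma_k$ and are active in the shortened model is bounded, and these conditions do not involve the layers of $I_i$. So we may discard any event of sufficiently small probability that concerns only those layers and auxiliary randomness.

\textbf{Step 3.} On $\mathcal S_i$ choose such a ripe site. Take it as origin, with $W_k$, $k$ and $\sigma_k$ as units. Choose a small $\kappa$ with two properties. First, geodesics from the sources to $(\pm2,\kappa)$ have moved by less than $\frac12$ since time $0$, so that
\begin{equation}\label{eq:margin}
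D(2,\kappa)-D(-2,\kappa)\ge m_0 .
\end{equation}
Second, with high probability $|L+Q|\le m_0/100$ across the times $[\kappa,2\kappa]$, for all endpoints in $[-3,3]$.

The \emph{reference triple} has sources $(\pm2,\kappa)$ and sink $(b',2\kappa)$. Apply Theorem~\ref{thm:tight}(iii),(iv), in both directions of time, and use the ordering of geodesics. By averaging, we can fix $b'\in[-1,1]$ so that the following holds with high probability. The reference geodesics stay in a fixed box $B_0=[-A,A]\times[\kappa,2\kappa]$ and merge at a positive distance from its boundary. Moreover, the merge point and the mark do not change when the three endpoints move by at most some $\epsilon'>0$. Let $\chi_k$ be the mean mark of the reference triple when paths are confined to $B_0$.

Replace the points of $B_0$ by a fresh sample. Next take a large $H$ and then a small $\zeta$. Let $B_1,B_2,B_3$ be the boxes of width $\zeta$, centered at $-2,2,b'$, that occupy the middle thirds of $[\kappa-\zeta,\kappa]$, $[\kappa-\zeta,\kappa]$ and $[2\kappa,2\kappa+\zeta]$, respectively. Insert spikes in them. Let $H_j$ be the passage time along the center of $B_j$, across its interval of length $\zeta$, when only the spike in $B_j$ is present.

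We take $H_3\ge H$. In $B_1$ and $B_2$ we stop the insertion early. By \eqref{eq:comp} and \eqref{eq:env}, the value of $H_j$ is asymptotically equicontinuous in the time at which we stop. It runs from about $0$ to as large a value as we please. So we can choose these times from a fixed finite grid to make $H_1,H_2\in[H,H+C]$ and
$$\bigl[h_1(-2,\kappa)+H_1-Q_1\bigr]-\bigl[h_1(2,\kappa)+H_2-Q_2\bigr]=\frac{m_0}2\pm\frac{m_0}{100}.$$
Here $Q_1,Q_2$ are the values of $Q$ from the reference sources to the reference sink. This choice does not use the fresh points in $B_0$.

Call the old configuration $\omega$ and the new one $\omega'$. The segment of a path between its first and last new points in $B_j$ has weight at most $H_j+o_\zeta(1)$. Moving between $B_1$ and $B_2$ costs $c/\zeta$, which exceeds the possible gain. The old $h_1,h_2,g$ vary by $O(1)$ near the site, and the fresh points change weights by $O(1)$. So for large $H$, each geodesic uses $B_3$ and exactly one of $B_1,B_2$. Since $h_1$ and $h_2$ vary by $o_\zeta(1)$ on each box, the last display makes $a_1$ choose $B_1$, and \eqref{eq:margin} makes $a_2$ choose $B_2$. By \eqref{eq:holder}, the geodesics are within $\epsilon'$ of the reference endpoints at times $\kappa$ and $2\kappa$. Hence $J(\omega')$ is the reference mark of the fresh sample, outside an event of probability $\approx0$.

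\textbf{Step 4.} Let $u$ denote the choice made in Step 3, namely the site and the two grid times. The law of $\omega'$ on the event that $u$ is chosen has a bounded density $\varrho_u$, which does not depend on the points in $B_0(u)$. Put
$$\varrho=\sum_u\varrho_u\,\one\{\text{the level-}(i-C_2)\text{ box of the merge point lies in }B_0(u)\}.$$
This function is $\cG_{i-C_2}$-measurable. It is bounded uniformly in $i$ and $M$, because the merge point leaves boundedly many choices of $u$.

For large $C_2$, the following hold on $\mathcal S_i$ outside an event of probability $\approx0$. The indicator above equals $1$ for $\omega'$. Both merge points, and all the alterations, lie in one box of level $i+C_2$. In that case every $\cG_{i+C_2}$-measurable variable takes the same value at $\omega$ and $\omega'$.

Let $\Theta$ be the sign of $J_{i+C_2}-\chi_k$. The fresh sample is independent of $\omega$ and $u$. So, on average over $i$,
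\begin{align*}
\chi_k\E[\one_{\mathcal S_i}\Theta]&\approx\E[\one_{\mathcal S_i}\Theta(\omega')J(\omega')]\approx\E[\varrho\,\Theta J]=\E[\varrho\,\Theta J_{i-C_2}]\\
&\approx\E[\varrho\,\Theta J_{i+C_2}]\approx\E[\one_{\mathcal S_i}\Theta J_{i+C_2}].
\end{align*}
Here we used \eqref{eq:mart} with $M$ large. Thus $\E|J_{i+C_2}-\chi_k|\approx0$ on average, as required.
\end{proof}

\section{Identification of the limit\label{sec:limit}}

Let $N=\lfloor1/\lambda\rfloor$. Pass to a subsequence along which $N^{-1/3}L(xN^{2/3},sN;yN^{2/3},tN)$ converges in law to a field $\cM$, and along which $\E J\to\chi$ for one separated sequence of length $N$. By Theorem~\ref{thm:tight}, $0<\chi<\infty$.

\begin{theorem}\label{thm:tw}
There is $a>0$ such that, for every $t>0$, the variable $(at)^{-1/3}\cM(0,0;0,t)$ has distribution function $F_2$.
\end{theorem}

For an independent two-sided Brownian motion $B$, write $B_t(y)=\max_x[B(x)+\cM(x,0;y,t)]$.

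\begin{lemma}\label{lem:bm}
If $B$ has variance $2\chi$ per unit length, then $B_t$ has the same increments in law as $B$.
\end{lemma}

\begin{proof}
Take a sink $b$ at time $TN$, uniform on $[-W_{TN},W_{TN}]$, and put $h(x)=L(x,0;b,TN)$. Let $\beta$ fall linearly from $1$ at time $0$ to $0$ at time $TN$. For the geodesic $\pi$ from $x$,
$$h'(x)=P-\sum_i\beta(i)\alpha_i(\pi),\qquad P=\frac1{TN}\int V'(\pi').$$
The translation used in Corollary~\ref{cor:ward}, now applied to the source as well, gives $\|P\|_2\lesssim(TN)^{-1/3}$.

Rescale, and let $F$ be a bounded smooth function, with bounded derivatives, of the increments of $h$ between points $y_1,\dots,y_m$. Apply Proposition~\ref{prop:ibp} and integrate in $x$. We obtain
\begin{multline*}
\E\bigl[F\cdot(h(x_2)-h(x_1))\bigr]\\
=-\sum_j\int_{x_1}^{x_2}\operatorname{sign}(x-y_j)\,\E[\partial_jF\cdot\beta(\tau)J]\,dx+O(T^{-1/3}),
\end{multline*}
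where $J$ and $\tau$ refer to the sources $x$ and $y_j$. Let $N\to\infty$. By Theorem~\ref{thm:mix} we may replace $J$ by $\chi$, with domination provided by Theorem~\ref{thm:tight}(i). Then let $T\to\infty$. By Theorem~\ref{thm:tight}(iv), $\beta(\tau)\to1$.

By Lemma~\ref{lem:env}(c), the increments of $h$ are equicontinuous and have bounded moments, uniformly in $T$. Their limits therefore satisfy the Gaussian integration by parts formula for Brownian motion of variance $2\chi$. Taking $F$ to be a complex exponential shows that this formula determines the law.

Finally apply \eqref{eq:comp} at rescaled time $t$. The maximizer is tight, again by Lemma~\ref{lem:env}(c). The profile at time $t$ is independent of the earlier layers and has the same Brownian limit. This proves the invariance in reversed time, and the model is symmetric under time reversal.
\end{proof}

Multiply $\cM$ by a constant so that the variance in Lemma~\ref{lem:bm} is $2$. Then $\cM$ has the following properties.
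\begin{enumerate}
\item[(H1)] It is continuous and translation invariant, satisfies \eqref{eq:comp}, and is independent on disjoint time intervals.
\item[(H2)] For some $c_0>0$, $|\cM(x,0;y,t)+c_0(x-y)^2/t|\le Z_t\,t^{1/3}(1+(|x|+|y|)t^{-2/3})^\gamma$, where the moments of $Z_t$ are bounded uniformly in $t$.
\item[(H3)] Let $R\ge d\ge t^{2/3}$, and restrict $\cM(x,0;y,t)$ to $|x-y|\le d/4$. Its parts with $y\in[d,R]$ and with $y\in[-R,-d]$ are independent, up to a total variation error $O((R/d)(t^{2/3}/d)^q)$ for every $q$.
\item[(H4)] It preserves the increments of Brownian motion of variance $2$.
\end{enumerate}
Property (H3) holds because, with the stated error, the relevant geodesics stay in opposite half-planes before the limit is taken.

The directed landscape $\cL$ has the same four properties. For (H1) and (H2) see \cite[Definition 10.1 and Corollary 10.7]{DOV}. Property (H3) follows as above, because $\cL$ and its geodesics are limits of Poisson last passage percolation \cite{DV}. Property (H4) is the invariance of Brownian motion for the KPZ fixed point \cite{MQR}, of which $B_t$ is a realization \cite{DV}. Also $t^{-1/3}\cL(0,0;0,t)$ has distribution function $F_2$ \cite{DOV}. These are the only facts about solvable models that we use.

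Call an error \emph{negligible} if it is $O((t^{2/3}/d)^q)$ for every $q$. We work on ranges where $R/d$ is polynomial in $d/t^{2/3}$. By (H2) and (H3), for each $x$ the following two collections are independent up to a negligible error:
\begin{equation}\label{eq:local}
\begin{split}
&\{B(u)-B(x):u\le x\}\cup\{B_t(y)-B(x):y\le x-d\},\\
&\{B(u)-B(x):u\ge x\}\cup\{B_t(y)-B(x):y\ge x+d\}.
\end{split}
\end{equation}

\begin{lemma}\label{lem:gap}
Assume \textup{(H1)--(H4)}. There is $\kappa\ge0$ with the following property. Fix a small $\zeta>0$, let $t\to0$, and put $d=t^{2/3-\zeta}$. For $y_1\le y_2$, let
$$U=B_t(y_1)-B(y_1-d),\qquad U'=B(y_2+d)-B_t(y_2).$$
Up to a negligible error in total variation, $U$, $U'$ and the increments of $B_t$ on $[y_1,y_2]$ are independent, and $U$ and $-U'$ have a common law that depends only on $d$ and $\kappa t$.
\end{lemma}

\begin{proof}
At first let $t>0$ and $d\ge t^{2/3}$ be arbitrary, and let $\Xi$ denote the increments of $B_t$ on $[y_1,y_2]$. Put
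$$\tilde U=B(y_1-d)-B_t(y_1-2d),\qquad\tilde U'=B_t(y_2+2d)-B(y_2+d).$$
By \eqref{eq:local}, the three objects $\tilde U$, $(U,\Xi,U')$ and $\tilde U'$ are independent up to a negligible error. By (H4), the three objects $\tilde U+U$, $\Xi$ and $U'+\tilde U'$ are independent Brownian increments. Hence the mixed cumulants of $U$, $\Xi$ and $U'$ are negligible. Dividing by the characteristic functions of $\tilde U$ and $\tilde U'$, we also get, up to a negligible error,
\begin{equation}\label{eq:factor}
\E\bigl[e^{i\theta U}\psi(\Xi)e^{i\theta'U'}\bigr]=\E e^{i\theta U}\,\E\psi(\Xi)\,\E e^{i\theta'U'}
\end{equation}
for $|\psi|\le1$ and $|\theta|,|\theta'|\le c/\sqrt d$.

Increasing $d$ adds an almost independent Gaussian variable to $U$. So the $p$th cumulant of $U$, less $2d$ if $p=2$, is negligibly far from a limit $\kappa_p(t)=O(t^{p/3})$. The corresponding limit for $U'$ is $-\kappa_p(t)$, since $\tilde U+U$ is Gaussian. The vanishing of the mixed cumulants, with (H1), gives $\kappa_p(t+t')=\kappa_p(t)+\kappa_p(t')$. A linear function that is $O(t^{p/3})$ on all of $(0,\infty)$ vanishes unless $p=3$. Write $\kappa_3(t)=\kappa t$.

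To see that $\kappa\ge0$, put $T=B(y_2+d)-B(y_1-d)$ and $X=B_t(y_1)-B(y_1)$. Up to a negligible error, $\kappa t$ is the joint cumulant of $(U,T,T)$, which equals that of $(X,T,T)$. This is the second derivative at $\theta=0$ of the mean of $X$ under the tilt $e^{\theta T}$. The tilt adds a drift to $B$, and $X$ is a convex function of that drift. So $\kappa\ge0$.

Now let $d=t^{2/3-\zeta}$ and $d'=t^{2/3-\zeta/2}$. Up to a negligible error, each of $U,U'$ is its analogue for $d'$ plus an independent Gaussian variable of variance $2(d-d')$. So only frequencies $|\theta|\le t^{-\zeta/8}/\sqrt d$ matter, and these satisfy $|\theta|\sqrt{d'}\le t^{\zeta/8}$. For them \eqref{eq:factor} applies with $d'$. Taylor expansion to arbitrary order gives
$$\E e^{i\theta U}=\E e^{-i\theta U'}=\exp(-d\theta^2-i\kappa t\theta^3/6)$$
up to a negligible error. Fourier inversion completes the proof.
\end{proof}

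Fix a bounded, compactly supported probability density $\phi$ on $\Rr^2$. For functions $f,g$ with values in $[-\infty,\infty)$, put $(\cM_tg)(x)=\max_y[\cM(x,0;y,t)+g(y)]$ and
$$\Psi(f,g)=\iiint\Pr\bigl[f(\cdot-v)+u<B+r<-g\text{ on }\Rr\bigr]\,dr\,\phi(u,v)\,du\,dv .$$

\begin{proposition}[Duality]\label{prop:dual}
Let $\cM$ and $\cM'$ satisfy \textup{(H1)--(H4)} with the same $\kappa$. Let each of $f,g$ be finite on a nonempty finite set and $-\infty$ elsewhere. Then $\E\Psi(f,\cM_Tg)=\E\Psi(\cM'_Tf,g)$ for all $T>0$. If $\kappa=0$, both sides equal $\Psi(f,g)$.
\end{proposition}

\begin{proof}
We move time from one side to the other in steps of length $t$. By (H1) and (H2), it suffices to prove
\begin{equation}\label{eq:step}
\E\Psi(f,\cM_tg)=\E\Psi(\cM'_tf,g)+o(t)
\end{equation}
uniformly over $f,g$ that are at most $t^{-\zeta/2}-cx^2$ and are at least $-t^{-\zeta/2}$ at some bounded point. Up to a negligible error, we may restrict to $|x|,|r|\le t^{-\zeta}$.

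Both sides of \eqref{eq:step} measure the event
$$\mathcal E=\{h>f(\cdot-v)+u\ \text{ and }\ h'<-g\}.$$
On the left $(h,h')=(r+B,\,r+B_t)$. On the right $(h,h')=(r-B_t,\,r-B)$, with $B_t$ driven by $\cM'$. Put $d=t^{2/3-\zeta}$ and $\vartheta=d^{1/2}t^{-\zeta}$. Outside a negligible event, $|h-h'|$ and the oscillation of $h$ over any length $10d$ are below $\vartheta/10$.

Scan from left to right in blocks of length $d$, watching only one of the two functions, beginning with $h$. At the end $x$ of a block of $h$, ask whether the upper barrier comes within $\vartheta$ of $h(x)$ on $[x,x+2d]$. If it does, skip one block and continue with $h'$. Return to $h$ by the same rule for the lower barrier.

The observed process has the same law on both sides of \eqref{eq:step}, up to a negligible error. Indeed, its initial value has Lebesgue distribution. Whenever $B$ is being watched, \eqref{eq:local} makes the future independent of the observed past. Lemma~\ref{lem:gap} gives the law of each excursion to $B_t$, after summing over the polynomially many positions of its ends. So on both sides the observed process consists of Brownian pieces, a jump distributed as $U$ at each switch from $h$ to $h'$, and a jump distributed as $-U$ at each switch back.

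The barrier that is not being checked is always at a safe distance, unless both barriers come within $3\vartheta$ of $h(x)$ on $[x-5d,x+5d]$ for some grid point $x$. Call this a \emph{pinch}. Thus $\mathcal E$ differs from an event determined by the observed process only where there is a pinch and both constraints hold up to $\vartheta$.

It remains to bound the measure of that set. Write $B$ for whichever of $\pm B$ appears in $(h,h')$. A pinch at $x$ confines $r$, and then $u$, to intervals of length $O(\vartheta)$. It also forces the event
$$A_x=\Bigl\{B(x)+\sup_{|y-x|\le5d}g(y)\ge\sup(B+g)-C\vartheta\Bigr\},$$
and the analogous event $A'_{x,v}$ for $-B$ and $f(\cdot-v)$. The first is increasing in the increments of $B$ to the left of $x$, and decreasing in those to the right. The second has the opposite monotonicity. Harris's inequality gives $\Pr[A_x\cap A'_{x,v}]\le\Pr[A_x]\Pr[A'_{x,v}]$.

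Add to $B$ a tent of height $C'\vartheta$ and half-width $\vartheta^2$, centered at $x$. Its Cameron--Martin norm is bounded. On $A_x$, outside a negligible event, it brings the maximizer of $B+g$ within $\vartheta^2$ of $x$. So $\Pr[A_x]$ is at most a constant times the $(1-\zeta)$th power of the probability that the maximizer lies there, plus a negligible term. By H\"older's inequality,
$$\sum_x\Pr[A_x]\lesssim t^{-C\zeta}\vartheta^2/d,\qquad\iint\Pr[A'_{x,v}]\,\one\{\phi(u,v)>0\}\,du\,dv\lesssim t^{-C\zeta}\vartheta^2 .$$
The pinches therefore have measure $O(t^{-C\zeta}\vartheta^6/d)=O(t^{4/3-C\zeta})$, which proves \eqref{eq:step} for small $\zeta$. If $\kappa=0$, the same argument applies with $h=h'$ on the right.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Let $g$ be $0$ at the origin and $-\infty$ elsewhere. The numbers $\E\Psi(f,\cM_tg)$, for all $f$ and $\phi$, are the integrals of the function
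$$\mathsf b\mapsto\Pr\bigl[\max_x(\mathsf b(x)+\cM(x,0;0,t))<0\bigr]$$
over a determining class of sets of paths $\mathsf b=B+r$. They therefore determine this function almost everywhere. Brownian motion has full support on compact intervals, so we may take $\mathsf b$ sharply peaked at a point $x$. Hence they determine the law of $\cM(x,0;0,t)$.

If $\kappa=0$, Proposition~\ref{prop:dual} would give $\cM(x,0;0,t)=-\infty$ for $x\ne0$. So $\kappa>0$, and the same is true of $\cL$. Change the time in $\cL$ linearly so that the two values of $\kappa$ agree. Applying Proposition~\ref{prop:dual} twice gives
$$\E\Psi(f,\cM_tg)=\E\Psi(\cL_tf,g)=\E\Psi(f,\cL_tg).$$
Thus $\cM(0,0;0,t)$ and $\cL(0,0;0,t)$ have the same law.
\end{proof}

\section{The limit law of the diameter\label{sec:diam}}

Put $\ell=\lambda(1+\delta\mu)$. Let $s_n$ be $\delta$ times the ratio of the standard deviations of $X_N$ and of $F_2$, where $N=\lfloor1/\lambda\rfloor$. Theorem~\ref{thm:tw} applies along every subsequence, and moments converge. So $s_n=\Theta(\delta N^{1/3})=\Theta(n^{-2/3}\lambda^{-5/3})$. Write $R_k=R_k^1$. By Proposition~\ref{prop:coupling}, if $k\lambda\to\rho$ then
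\begin{equation}\label{eq:R}
\frac{R_k-k\ell}{\rho^{1/3}s_n\ell}\quad\text{converges in law to }F_2 .
\end{equation}
Moreover, $R_k$ is attained by a \emph{straight} walk $z_0,\dots,z_k$: each step is $\lambda(u+o(1))$, where $u$ is the direction of the ray.

With high probability, every point of a bounded convex region is within $o(\lambda)$ of a vertex. So any two points $x,y$ of the region are joined in at most
\begin{equation}\label{eq:crude}
\bigl\lceil(1+o(1))|x-y|/\lambda\bigr\rceil
\end{equation}
steps. This allows us to shorten a straight walk at either end.

\begin{lemma}\label{lem:short}
Suppose that $x-z_0$ has length $r\le k\lambda/100$ and makes an angle at most $\pi/4$ with $u$. Then $x$ is joined to $z_j$ in at most $j$ steps, where $j=1$ if $r\le\lambda/2$ and $j=\lceil10r/\lambda\rceil$ otherwise.
\end{lemma}

\begin{proof}
In the first case $|x-z_1|\le|z_0-z_1|$. In the second, $|x-z_j|\le(1+o(1))j\lambda-0.6r\le0.96j\lambda$, and \eqref{eq:crude} applies.
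\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By monotonicity we may assume that $k\lambda\to\rho$, where $\rho=\sqrt2$ in (ii). We first take $\Pi\cap\Omega$ as the vertex set.

For (i), use the ray from $x$ through $y$. If $d_G(x,y)\le k$, then $R_k\ge\rho$. The converse holds with high probability, by Lemma~\ref{lem:short} applied at the far end. Now use \eqref{eq:R}.

For (ii), let $E_1$ and $E_2$ be the events $\{R_k\ge\sqrt2\}$ for the two diagonals. Suppose that both occur. Two vertices within a small constant distance of opposite corners are joined in $k$ steps, by Lemma~\ref{lem:short} applied at both ends; the part of the walk that is used lies in the square. All other pairs are joined in fewer than $k$ steps, by \eqref{eq:crude}. So $\diam(G)\le k$.

Conversely, let $x$ and $y$ be the vertices nearest to the ends of the first diagonal. They lie at distance of order $n^{-1/2}$ from the corners, and $n^{-1/2}=o(s_n\ell)$ by \eqref{eq:range}. Given $x$ and $y$, the other vertices are dominated by a Poisson process. So \eqref{eq:R} gives $\Pr[d_G(x,y)\le k]\le\Pr[E_1]+o(1)$. We have just seen that $E_1$ implies this event, so the two events agree up to $o(1)$. Hence $\{\diam(G)\le k\}$ agrees with $E_1\cap E_2$ up to $o(1)$.

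We next show that $E_1$ and $E_2$ are asymptotically independent. Put $j=\lceil k^{0.8}\rceil$ and $r=j\ell-\lambda\delta k^{0.3}$. Delete from the plane the strip of width $r$ that passes through the center of the square at right angles to the first diagonal, and close the gap. The remaining points again form a Poisson process. Let $\tilde E_1$ be the event that they carry a straight walk of $k-j$ steps that reaches distance at least $\sqrt2-r$ along the diagonal and stays within $\lambda\delta^{1/2}k^{0.7}$ of it. By \eqref{eq:R} and \eqref{eq:holder}, $\Pr[\tilde E_1]=\Pr[E_1]+o(1)$.

When the strip is restored, one step of this walk is stretched to length at most $\lambda+r$. Since $j^{1/3}\le k^{0.27}$ and $k\ge n^{1/4}$, Lemma~\ref{lem:env}(a) shows that $\Pr[R_{j+1}<\lambda+r]$ is smaller than every power of $n$. By the Mecke formula and Lemma~\ref{lem:short}, with high probability every such stretched step can be replaced by $j+1$ steps. So $\tilde E_1$ implies $E_1$, and the two events agree up to $o(1)$. Define $\tilde E_2$ likewise. The events $\tilde E_1$ and $\tilde E_2$ depend on disjoint regions, which proves (ii) for the Poisson vertex set.

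Finally, couple the two vertex sets so that one is obtained from the other by deleting about $\sqrt n$ random points. Since $k=o(\sqrt n)$, a given walk of $k$ steps survives the deletion with high probability, and so do the vertices nearest to the corners. Each event above is certified by at most two such walks, together with \eqref{eq:crude}. The conclusions therefore hold for $n$ uniform points.
\end{proof}

We end by noting what Theorem~\ref{thm:main} leaves open. It fixes the order of $s_n$, but we have not shown that $s_nn^{2/3}\lambda^{5/3}$ converges. The range \eqref{eq:range} stops a power of $\ln n$ short of the connectivity threshold. In the disk of \cite{EMY}, part (i) applies after rescaling, but the diameter is a maximum over a growing number of directions, and its law would require moderate deviation estimates.

\appendix
\section{Facts about passage times and near-geodesics}

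We prove the three parts of Lemma~\ref{lem:env}.

\subsection{Chaining}
At level $l$, consider the grid with time step $2^l$ and space step $W_{2^l}$, for times $O(k)$ and positions $O(AW_k)$. It has at most $(CAk/2^l)^C$ pairs of points whose times differ by $O(2^l)$. By Corollary~\ref{cor:curv} and \eqref{eq:reg}, the largest value of $(|L+Q|-C\delta^{1/4}Q)_+$ over these pairs has $L^p$ norm at most
$$C(Ak/2^l)^{C/p}(2^l/k)^{1/10}e^p\sigma_k .$$
For time differences $O(1)$ and arbitrary positions, the same bound follows from \eqref{eq:trivial}.

Given $p$ and $q$ at integer times, approximate the segment between them by a polygon through grid points. Its levels increase and then decrease, with boundedly many edges at each level $2^l\le t-s$. Rounding adds $O(\sigma_{2^l})$ to $\sum Q$ at level $l$. Superadditivity and summation over $l$ give the lower bound on $L(p,q)$.

For the upper bound, prolong the segment in both directions, by times of order $t-s$, to grid points $p^-$ and $q^+$ of the corresponding level. Then use
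$$L(p,q)\le L(p^-,q^+)-L(p^-,p)-L(q,q^+).$$
This multiplies the term $\delta^{1/4}Q$ by a constant, which is absorbed in $\eta$. An endpoint at a layer time is reached from an integer time by a deterministic half step, and \eqref{eq:comp} extends the bounds to it. Finally $Z\lesssim1+\sum A^{-\gamma}E_A/\sigma_k$, where the sum is over dyadic $A$. This proves (a).

\subsection{Concatenation}
Cut a geodesic from $p$ to $q$ at the ends of the $I_m$. Let $x$ be the largest distance of a cut point from the chord, and let $y$ be the largest distance of $p$ or $q$ from $z$. The pieces satisfy $\sum Q\ge Q(p,q)+x^2/(t-s)$. By \eqref{eq:reg}, their error terms in \eqref{eq:env}, other than $\eta Q$, add up to at most
$$CK\sigma_k\Bigl(\frac{t-s}k\Bigr)^{1/20}\Bigl(1+\frac{x+y}{W_k}\Bigr)^\gamma\sum_m(k_m/k)^{1/20-2\gamma}.$$
The sum is bounded. Maximizing over $x$ gives the upper bound in (b). The lower bound follows by placing the cut points on the chord.

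\subsection{Straightness}
For dyadic $k'\ge32k$, let $v(k')$ be the mean velocity of $\pi$ on $[t-k',t+k']\cap[u,u']$, and let $x$ be its largest distance from the chord there. Put $Z'=K(k'/k)^{2\gamma}$. This part of $\pi$ is within $K\sigma_k$ of optimal. Cut it at the farthest point and at the joining point, and apply \eqref{eq:env}. We get
$$\frac{x^2}{k'}\lesssim\eta k'v(k')^2+Z'\sigma_{k'}\Bigl(1+\frac{x+k'|v(k')|+AW_k}{W_{k'}}\Bigr)^\gamma .$$
For any fixed $\epsilon>0$ it follows that $x\le\epsilon k'|v(k')|+C(Z'+A)W_{k'}$, and hence that
$$|v(k'/2)|\le(1+C\epsilon)|v(k')|+C(Z'+A)W_{k'}/k' .$$
By \eqref{eq:reg}, the ratio $W_{k'}/k'$ grows by a factor of at least $2^{1/6}$ when $k'$ is halved. Starting from the hypothesis at the top scale, we obtain $|v(k')|\lesssim(K+A)(k'/k)^{2\gamma}W_{k'}/k'$. Together with the bound on $x$, this proves (c).

\end{document}
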